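\documentclass[11pt,a4paper,twoside]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\Proj}{{\rm Proj}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\Pk}{{\cal P}}

\begin{document}

\title{\bf Symmetric subsets and Pisier's $K$-convexity inequality for non-symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\small
It is shown that every convex body in $\R^n$ contains a centrally symmetric convex subset which, after a dilation by $Cn^{1/4}$, has at least the mean width of the body and, up to a constant factor, at least its Euclidean metric entropy at every scale. The order $n^{1/4}$ is optimal in both statements, and it is attained by the set of positive semidefinite matrices of trace one. We also determine, for all $l$ and $n$, how much of the volume of a given $l$-dimensional projection a symmetric subset can retain.

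The proofs rest on conditioning two independent points of an exponentially tilted measure on their midpoint.

As an application we find the growth exponent in the non-symmetric version of Pisier's $K$-convexity inequality. For bodies with barycentre or Santal\'o point at the origin, the Gaussian projection of mean-zero functions has norm $O(n^{1/4}\sqrt{\log n})$, and there are bodies for which it is at least $cn^{1/4}$ wherever the origin is placed.
\end{abstract}

\section{Introduction}\label{sec:intro}

For a convex body $K$ in $\R^n$ and a point $z\in K$, set
\begin{equation*}
\underline{K}_z:=(K-z)\cap(z-K).
\end{equation*}
Then $z+\underline K_z$ is the largest subset of $K$ which is symmetric about $z$. Results of the local theory are usually transferred to a non-symmetric body by enclosing it between $\underline K_z$ and the difference body $K-K$. The outer approximation changes mean width and metric entropy by constant factors only, so the price of the transfer is decided by the size of $\underline K_z$.

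When size means volume, the price is small. Stein \cite{Stein} observed that $|\underline K_z|\gs 2^{-n}|K|$ for some $z$, and V.~Milman and Pajor \cite{MP} proved this with $z$ the barycentre (see \cite{Grunbaum} for the history of this measure of symmetry, and \cite{HSTV,CHMT} for improvements). Parameters which are governed by fewer than $n$ dimensions behave differently. Rudelson \cite{Rud-a} compared $l$-dimensional sections of $K-K$ and of $K$ with a loss of $\min\{\sqrt l,n/l\}$ in the volume radius, and the maximum of this expression is the $n^{1/3}$ in his $MM^*$-estimate \cite{Rud-b}. Vritsiou \cite{Vritsiou} obtained regular $M$-ellipsoids for non-symmetric bodies from a comparison of the projections of $K$ and $\underline K_z$.

More recent work gives optimal estimates for bodies in special positions, such as the isotropic one \cite{BK,Bizeul,PP,Braz}. Here we ask how large a symmetric subset can be found when the position is arbitrary. We write $M^*$ for the mean width, and $N(A,tB_2^n)$ for the least number of Euclidean balls of radius $t$ that cover $A$. A diameter of $K$ is a symmetric subset whose mean width is at least $cM^*(K)/\sqrt n$. The correct loss turns out to be $n^{1/4}$.

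\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every convex body $K$ in $\R^n$ contains a point $z$ for which
\begin{equation}\label{eq:main-width}
M^*(K)\ls Cn^{1/4}M^*(\underline K_z)
\end{equation}
and
\begin{equation}\label{eq:main-cover}
N(K,Cn^{1/4}tB_2^n)\ls N(\underline K_z,tB_2^n)^{C}\qquad\hbox{for every } t>0.
\end{equation}
If only \eqref{eq:main-width} is required, one may take $C=9$. In neither inequality can $n^{1/4}$ be replaced by a quantity of smaller order.
\end{theorem}

The exponent arises as the maximum over $l$ of $\min\{\sqrt l,\sqrt{n/l}\}$, and the next result shows that this is the exact loss in each dimension $l$.

\begin{theorem}\label{thm:proj}
Let $K$ be a convex body in $\R^n$, let $1\ls l\ls n$, and let $F\in G_{n,l}$. There is $z\in K$ such that
\begin{equation*}
|\Proj_F(K)|^{1/l}\ls C\min\Bigl\{\sqrt l,\sqrt{\tfrac nl}\Bigr\}\,|\Proj_F(\underline K_z)|^{1/l},
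\end{equation*}
where $C$ is an absolute constant. The factor is of optimal order for all $l$ and $n$.
\end{theorem}

With $z$ fixed at the Santal\'o point, Vritsiou \cite{Vritsiou} had the factor $(n/l)^3$. Brazitikos \cite{Braz} has reduced it to $n/l$, both for this point and for the barycentre. No centre chosen independently of $F$ can do better than $n/l$ (see Section \ref{sec:remarks}).

\medskip

Our application concerns Pisier's inequality. Let $G=(g_1,\ldots,g_m)$ be a standard Gaussian vector, let $0\in{\rm int}(K)$, and let $\|\cdot\|_K$ be the Minkowski functional of $K$. Define $\kappa(K)$ to be the least constant such that, for every $m$ and every square-integrable $f:\R^m\to\R^n$ with $\E f(G)=0$,
\begin{equation}\label{eq:def-kappa}
\Bigl(\E\Bigl\|\sum_{i=1}^m g_ix_i\Bigr\|_K^2\Bigr)^{1/2}\ls\kappa(K)\bigl(\E\|f(G)\|_K^2\bigr)^{1/2},\qquad\hbox{where } x_i=\E[g_if(G)].
\end{equation}
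For $K=-K$ this is, within a factor of $2$, the Gaussian $K$-convexity constant, and Pisier's inequality says that $\kappa(K)\ls C\log(2n)$ (see \cite[Chapter 2]{Pisier-book}). Without symmetry some restriction on $f$ is needed, because on all functions the Rademacher projection for the simplex has norm at least $n/2$ \cite{Rud-b}. The idea of modifying the constant for this reason is due to Banaszczyk, Litvak, Pajor and Szarek \cite{BLPS}, whose method gives estimates of order $\sqrt n$. We are not aware of an earlier general bound for $\kappa$ with a smaller power of $n$.

\begin{theorem}\label{thm:kappa}
If $K$ is a convex body in $\R^n$ with $0\in{\rm int}(K)$ and $-K\subseteq sK$, then
\begin{equation*}
\kappa(K)\ls Cn^{1/4}\sqrt{\log(3ns)}.
\end{equation*}
In particular, $\kappa(K)\ls Cn^{1/4}\sqrt{\log(2n)}$ when the barycentre or the Santal\'o point of $K$ is the origin. Conversely, for every $n\gs2$ there is a convex body $K$ in $\R^n$ such that $\kappa(K-z)\gs cn^{1/4}$ for all $z\in{\rm int}(K)$.
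\end{theorem}

Thus the logarithmic $MM^*$-estimate survives the loss of symmetry \cite{Bizeul}, while the inequality behind its classical proof fails by a power of the dimension, whatever the origin. Theorem \ref{thm:kappa} identifies this power, but it leaves a gap of $\sqrt{\log n}$ between the two bounds.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C,c_1,\ldots$ denote positive absolute constants, and $a\simeq b$ means $cb\ls a\ls Cb$. We use $|\cdot|$ for the Euclidean norm and for volume in the appropriate dimension, and we put $\omega_l=|B_2^l|\ls(2\pi e/l)^{l/2}$. The support function, polar and barycentre of $K$ are $h_K$, $K^\circ$ and $b(K)$. If $b(K)=0$, then $-K\subseteq nK$, and by polarity the same holds if the Santal\'o point is $0$.

For a bounded set $A\subset\R^m$ let $w(A):=\E\sup_{x\in A}\langle G,x\rangle$. This is invariant under translations and equals $\E|G|\cdot M^*(A)$. A set is \emph{$t$-separated} if its points are at mutual distances greater than $t$, and $\Pk(A,t)$ is the largest size of a $t$-separated subset of $A$. Then
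\begin{equation*}
N(A,tB_2^m)\ls\Pk(A,t)\ls N(A,\tfrac t2B_2^m).
\end{equation*}

\subsection{Classical inequalities}

The following facts can be found in \cite{AGM,Pisier-book}.
\begin{itemize}
\item Sudakov's inequality: $w(A)\gs ct\sqrt{\log\Pk(A,t)}$.
\item If $\varphi$ is $1$-Lipschitz, then ${\rm Var}\,\varphi(G)\ls1$ and ${\mathbb P}(\varphi(G)-\E\varphi(G)\gs t)\ls e^{-t^2/2}$ for $t>0$.
\item The Blaschke--Santal\'o inequality: $|Q|\,|(Q-b(Q))^\circ|\ls\omega_l^2$ for a convex body $Q\subset\R^l$.
\item The Dvoretzky--Rogers lemma: an origin-symmetric convex body $Q\subset\R^l$ contains vectors $v_1,\ldots,v_l$ with $|\det(v_1,\ldots,v_l)|\gs(l!/l^l)^{1/2}|Q|/\omega_l\gs e^{-l/2}|Q|/\omega_l$.
\end{itemize}

\subsection{Log-concave measures}\label{subsec:lc}

\noindent\emph{1. Caffarelli's contraction theorem.} A probability measure $\eta$ on a Euclidean space is \emph{$\beta$-strongly log-concave} if its density is $e^{-\beta|y|^2/2}$ times a log-concave function. By \cite{Caffarelli}, such an $\eta$ is the law of $T(G)$, where $T$ is a $\beta^{-1/2}$-Lipschitz gradient of a convex function. Consequently, for every $1$-Lipschitz $\varphi$ and $t>0$,
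\begin{equation}\label{eq:conc}
{\rm Var}_\eta(\varphi)\ls\frac1\beta\qquad\hbox{and}\qquad\eta\Bigl(\varphi\ls\int\varphi\,d\eta-t\Bigr)\ls e^{-\beta t^2/2}.
\end{equation}
Also, if $\eta$ is supported on $A$, then
\begin{equation}\label{eq:width-trace}
w(A)\gs\E\langle G,T(G)\rangle=\E\,\tr\,\nabla T(G)\gs\sqrt\beta\,\E\|\nabla T(G)\|_{\rm HS}^2\gs\sqrt\beta\,\tr\,\Cov(\eta).
\end{equation}
Here we integrated by parts, used $0\preceq\nabla T\preceq\beta^{-1/2}{\rm Id}$, and applied the Gaussian Poincar\'e inequality to each coordinate of $T$.

\medskip

\noindent\emph{2. The slicing theorem.} Klartag and Lehec \cite{KL} proved that every log-concave probability density $g$ on $\R^l$ satisfies
\begin{equation}\label{eq:slicing}
\sup g\ls C^l\det\Cov(g)^{-1/2}.
\end{equation}
We use this only for Theorem \ref{thm:proj}.

\medskip

\noindent\emph{3. The Bizeul--Klartag comparison.} If $X$ is a centred log-concave random vector in $\R^n$ with covariance $\Sigma$, and $G'$ is a standard Gaussian vector in $\R^n$, then every norm satisfies
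\begin{equation}\label{eq:BK}
\E\|\Sigma^{1/2}G'\|\ls C\sqrt{\log(2n)}\;\E\|X\|.
\end{equation}
This is due to Bizeul and Klartag \cite{BK}, combined with the dimension-free third-moment bound in \cite{Letwin}; see \cite[Theorem 1.2]{Bizeul} for this formulation. We use it only for Theorem \ref{thm:kappa}.

\medskip

\noindent\emph{4. A lower bound for the Laplace transform.} For a convex body $K\subset\R^n$ and $\xi\in\R^n$,
\begin{equation}\label{eq:laplace}
\log\Bigl(\frac1{|K|}\int_Ke^{\langle\xi,x\rangle}dx\Bigr)\gs\frac12h_K(\xi)+\frac12\langle\xi,b(K)\rangle-n\log2.
\end{equation}
To see this, let $x_\xi$ maximise $\langle\xi,\cdot\rangle$ on $K$, restrict the integral to $\frac12(x_\xi+K)$, and apply Jensen's inequality.

\section{Conditioning on a midpoint: the key estimate}\label{sec:key}

Exponential tilts were used by Klartag \cite{Klartag} to produce measures on $K$ with large covariance determinant. We use a Gaussian tilt to make the trace large, together with a Gaussian weight which keeps every eigenvalue small. Symmetry is then obtained by fixing a midpoint, as in Stein's argument. The quantity $w^2/n$ below also appears, in a different inequality, in \cite[Theorem 1.3]{Bizeul}.

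\begin{proposition}\label{prop:key}
Let $K$ be a convex body in $\R^n$, let $P:\R^n\to\R^m$ be linear, and let $d>0$ satisfy $d\gs\diam(PK)$. There is $z\in{\rm int}(K)$ such that the probability measure $\nu$ on $\underline K_z$ with density proportional to $\exp(-n|Px|^2/d^2)$ satisfies
\begin{equation}\label{eq:key}
\int|Px|^2\,d\nu(x)\gs\frac{w(PK)^2}{40\,n}.
\end{equation}
The measure $\nu$ is even and log-concave, and its image under $P$ is $(2n/d^2)$-strongly log-concave on the range of $P$.
\end{proposition}

\begin{proof}
The last sentence follows from Brunn's theorem. For \eqref{eq:key} we may assume that $w:=w(PK)>0$ and that $0\in K$, so that $|Px|\ls d$ on $K$. Put $\lambda=n/d^2$ and
\begin{equation*}
\Lambda(\theta):=\log\Bigl(\frac1{|K|}\int_K\exp\Bigl(\langle\theta,Px\rangle-\frac\lambda2|Px|^2\Bigr)dx\Bigr),\qquad\theta\in\R^m.
\end{equation*}
This function is smooth and convex, with bounded first and second derivatives, and $\Lambda(0)\ls0$. We have $\frac\lambda2|Px|^2\ls\frac n2$ on $K$, and $\log2+\frac12<\frac54$. Hence \eqref{eq:laplace}, applied with $\xi=tP^TG$, gives
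\begin{equation*}
\E\Lambda(tG)-\Lambda(0)\gs\frac{tw}2-\frac{5n}4\qquad(t>0).
\end{equation*}
On the other hand, by convexity and Gaussian integration by parts,
\begin{equation*}
\E\Lambda(tG)-\Lambda(0)\ls t\,\E\langle G,\nabla\Lambda(tG)\rangle=t^2\,\E\Delta\Lambda(tG).
\end{equation*}
The choice $t=5n/w$ shows that $\Delta\Lambda(\theta)\gs w^2/(20n)$ for some $\theta$.

Fix this $\theta$. Let $X,X'$ be independent points of $K$ with density proportional to $\exp(\langle\theta,Px\rangle-\frac\lambda2|Px|^2)$, and set $Z=\frac12(X+X')$ and $D=\frac12(X-X')$. Since $\Delta\Lambda(\theta)=\tr\,\Cov(PX)$, we have
\begin{equation*}
\E|PD|^2=\frac12\Delta\Lambda(\theta)\gs\frac{w^2}{40n}.
\end{equation*}
The density of $(Z,D)$ at $(z,x)$ is proportional to
\begin{equation*}
\exp\bigl(2\langle\theta,Pz\rangle-\lambda|Pz|^2\bigr)\cdot\exp\bigl(-\lambda|Px|^2\bigr)\,{\bf 1}_{\{z+x\in K,\ z-x\in K\}}.
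\end{equation*}
So the conditional law of $D$ given $Z=z$ is the measure $\nu$ of the statement, and \eqref{eq:key} holds for some $z\in{\rm int}(K)$.
\end{proof}

This already gives the estimate for the mean width. Take $P={\rm Id}$ and $d=\diam(K)$. By \eqref{eq:width-trace} and \eqref{eq:key} there is $z_1$ with
\begin{equation*}
w(\underline K_{z_1})\gs\frac{\sqrt{2n}}d\cdot\frac{w(K)^2}{40n}.
\end{equation*}
If $z_2$ is the midpoint of a diameter of $K$, then $w(\underline K_{z_2})\gs d/\sqrt{2\pi}$. The product of the two lower bounds is $w(K)^2/(40\sqrt{\pi n})$, and $40\sqrt\pi<81$. Hence one of the two points, which we call $z_*$, satisfies
\begin{equation}\label{eq:nine}
w(K)\ls9n^{1/4}\,w(\underline K_{z_*}).
\end{equation}

\section{Proving Theorems \ref{thm:main} and \ref{thm:proj}}\label{sec:proofs}

This section contains the inequalities; their optimality is shown in Section \ref{sec:remarks}.

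We need two local versions of the metric entropy. For the body $K$, and for an origin-symmetric compact convex set $L$, define
\begin{equation*}
k_K(t):=\max_{x\in\R^n}\log\Pk\bigl(K\cap(x+2tB_2^n),t\bigr),\qquad\ell_L(r):=\log\Pk\bigl(L\cap120rB_2^n,r\bigr).
\end{equation*}
Both functions are non-increasing, since a separated set can be contracted towards a point of the convex set. Moreover $k_K\ls n\log5$, and $k_K(t)=0$ for $t\gs\diam(K)$. Iterating the inequality $N(K,tB_2^n)\ls N(K,2tB_2^n)\,e^{k_K(t)}$ gives
\begin{equation}\label{eq:sum-upper}
\log N(K,tB_2^n)\ls\sum_{j\gs0}k_K(2^jt).
\end{equation}
Put $\phi(k):=\min\{\sqrt k,\sqrt{n/k}\}$.

\begin{lemma}\label{lem:local}
If $\log2\ls k\ls k_K(t)$, then $K$ contains a translate of an origin-symmetric compact convex set $L$ with $\ell_L\bigl(ct/\phi(k)\bigr)\gs ck$.
\end{lemma}

\begin{proof}
Let $A=K\cap(x+2tB_2^n)$ contain a $t$-separated set ${\cal N}$ with at least $e^k$ points. We give two constructions.

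\smallskip

(a) Let $j=\lceil k/\log9\rceil$, so that $1\ls j\ls2k$. The set ${\cal N}$ cannot lie within distance $t/4$ of an affine subspace of dimension $i<j$. Otherwise its projection onto that subspace would be a $\frac t2$-separated set in an $i$-dimensional ball of radius $2t$, and such a set has at most $9^i<e^k$ points. We can therefore pick $x_0,\ldots,x_j\in{\cal N}$, each at distance more than $t/4$ from the affine hull of its predecessors.

The parallelotope $\frac1j\sum_{i=1}^j[x_0,x_i]$ lies in $K$; let $L$ be its origin-symmetric translate. The $j$-dimensional volume of $L$ is at least $(t/4j)^j$. A uniform random point of $L$ has second moment at most $j\cdot(4t)^2/(12j^2)=4t^2/(3j)$. With $r=t/(70\sqrt j)$, Markov's inequality shows that half of the volume of $L$ lies in $120rB_2^n$. Thus
\begin{equation*}
e^{\ell_L(r)}\gs\frac{(t/4j)^j}{2\,\omega_jr^j}\gs\frac12\Bigl(\frac{70}{4\sqrt{2\pi e}}\Bigr)^j\gs2^j,
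\end{equation*}
and so $\ell_L\bigl(t/(100\sqrt k)\bigr)\gs ck$.

\smallskip

(b) The set $A$ is a convex body of diameter at most $4t$, and $w(A)\gs ct\sqrt k$ by Sudakov's inequality. Apply Proposition \ref{prop:key} to $A$ with $P={\rm Id}$ and $d=4t$. We obtain an even $\beta$-strongly log-concave measure $\nu$ on $L=\underline A_z$, where $\beta=n/(8t^2)$, such that
\begin{equation*}
\rho^2:=\int|x|^2d\nu\gs\frac{ct^2k}n,\qquad\hbox{and hence}\quad\beta\rho^2\gs c'k.
\end{equation*}
Suppose that $k\gs k_0:=64/c'$. For any $y\in\R^n$ the function $x\mapsto|x-y|$ has second moment at least $\rho^2$ and variance at most $1/\beta\ls\rho^2/64$, so its mean is at least $\rho/2$. By \eqref{eq:conc}, every ball of radius $\rho/4$ has measure at most $e^{-\beta\rho^2/32}$. Since $\nu(2\rho B_2^n)\gs\frac34$, it follows that
\begin{equation*}
e^{\ell_L(\rho/4)}\gs\tfrac34e^{\beta\rho^2/32}\gs e^{\beta\rho^2/64}.
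\end{equation*}
Therefore $\ell_L\bigl(ct\sqrt{k/n}\bigr)\gs ck$.

\smallskip

We use (b) when $k\gs\max\{\sqrt n,k_0\}$. In all other cases $\sqrt k\ls C\phi(k)$, and we use (a).
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}.}

\smallskip

{\bf Step 1.} Let $a_i=2^i\log2$, and let $I$ be the finite set of those $i\gs0$ for which $k_K(t)\gs a_i$ for some $t>0$. For $i\in I$ put $t_i=\sup\{t:k_K(t)\gs a_i\}$. Lemma \ref{lem:local}, applied at $t_i/2$, provides origin-symmetric sets $L_i$ and points $z_i$ with
\begin{equation*}
z_i+L_i\subseteq K\qquad\hbox{and}\qquad\ell_{L_i}\bigl(ct_i/\phi(a_i)\bigr)\gs ca_i.
\end{equation*}

\smallskip

{\bf Step 2.} We average the centres, as Rudelson does in \cite{Rud-b}. The numbers $\phi(a_i)$ decrease geometrically on both sides of $a_i\simeq\sqrt n$, so $\sum_{i\in I}\phi(a_i)\ls C_1n^{1/4}$. Set
\begin{equation*}
\alpha_i=\frac{\phi(a_i)}{2C_1n^{1/4}},\qquad z=\Bigl(1-\sum_{i\in I}\alpha_i\Bigr)z_*+\sum_{i\in I}\alpha_iz_i,\qquad L=\underline K_z.
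\end{equation*}
Since $\sum_i\alpha_i\ls\frac12$, convexity shows that $L$ contains $\frac12\underline K_{z_*}$ and every $\alpha_iL_i$. The first inclusion and \eqref{eq:nine} give \eqref{eq:main-width}. The others give $\ell_L(ct_i/n^{1/4})\gs ca_i$ for all $i\in I$.

If $k_K(t)>0$, then $a_i\ls k_K(t)<2a_i$ for some $i\in I$, and $t\ls t_i$. Thus, for an absolute constant $c_2>0$,
\begin{equation}\label{eq:local-compare}
\ell_L\bigl(c_2t/n^{1/4}\bigr)\gs c_2\,k_K(t)\qquad\hbox{for every }t>0.
\end{equation}

\smallskip

{\bf Step 3.} Let $x$ run over a $512r$-separated subset of $L$, and let $y$ run over a $2r$-separated subset of $L\cap240rB_2^n$. The points $\frac12(x+y)$ lie in $L$, and different pairs give points more than $r$ apart. Hence $\Pk(L,r)\gs\Pk(L,2^9r)\,e^{\ell_L(2r)}$. Iterating this and using the monotonicity of $\ell_L$, we get
\begin{equation*}
\log\Pk(L,r)\gs\sum_{j\gs0}\ell_L(2^{9j+1}r)\gs\frac19\sum_{j\gs0}\ell_L(2^{j+1}r).
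\end{equation*}
Take $2r=c_2t/n^{1/4}$. By \eqref{eq:sum-upper} and \eqref{eq:local-compare},
\begin{equation*}
\log N(K,tB_2^n)\ls\frac9{c_2}\log\Pk(L,r)\ls\frac9{c_2}\log N\Bigl(L,\frac{c_2t}{4n^{1/4}}B_2^n\Bigr),
\end{equation*}
which proves \eqref{eq:main-cover}.\qed

\bigskip

For Theorem \ref{thm:proj} we need a version of Stein's inequality whose constant depends only on the dimension of the projection.

\begin{lemma}\label{lem:stein}
Let $f$ be a log-concave probability density which vanishes outside $K$, and let $g$ be its marginal on $F\in G_{n,l}$. Then
\begin{equation*}
\sup_{z\in K}|\Proj_F(\underline K_z)|\gs2^{-l}\Bigl(\int_Fg^2\Bigr)^{-1}\gs\frac{2^{-l}}{\sup g}.
\end{equation*}
\end{lemma}

\begin{proof}
For $z\in K$ and $y\in F$ set
\begin{equation*}
\psi_z(y)=\int_{F^\perp}f(z+y+u)f(z-y-u)\,du.
\end{equation*}
The function $\psi_z$ is even, log-concave by Pr\'ekopa's theorem, and zero outside $\Proj_F(\underline K_z)$. Therefore
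\begin{equation*}
\int_F\psi_z\ls|\Proj_F(\underline K_z)|\,\psi_z(0).
\end{equation*}
Now integrate in $z$. The left-hand side integrates to $2^{-n}$, while $\int\psi_z(0)\,dz=2^{-(n-l)}\int_Fg^2$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:proj}.} Write $Q=\Proj_F(K)$.

\smallskip

{\bf Step 1.} The Dvoretzky--Rogers lemma, applied to $Q-Q$, gives points $x_i,x_i'\in K$ such that the vectors $\Proj_F(x_i-x_i')$, $1\ls i\ls l$, span a parallelotope of volume at least $e^{-l/2}|Q|/\omega_l$. The set $\frac1l\sum_i[x_i',x_i]$ is a symmetric subset of $K$, and its projection has volume at least
\begin{equation*}
l^{-l}e^{-l/2}|Q|/\omega_l\gs(c/\sqrt l)^l|Q|.
\end{equation*}
This gives the factor $\sqrt l$.

\smallskip

{\bf Step 2.} For the factor $\sqrt{n/l}$ we run the change of variables from \cite{Klartag} inside $F$. For $\theta\in F$ let
\begin{equation*}
\Lambda(\theta)=\log\Bigl(\frac1{|K|}\int_Ke^{\langle\theta,x\rangle}dx\Bigr).
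\end{equation*}
Then $\nabla\Lambda$ is a diffeomorphism of $F$ onto ${\rm int}(Q)$. Moreover $\nabla^2\Lambda(\theta)=\Cov(g_\theta)$, where $g_\theta$ is the marginal on $F$ of the probability density proportional to $e^{\langle\theta,x\rangle}{\bf 1}_K(x)$.

Let $q=b(Q)$ and $y'\in Q$, and consider the point
\begin{equation*}
y=\tfrac12\Proj_F\,b(K)+\tfrac12q+\tfrac14(y'-q)\in{\rm int}(Q).
\end{equation*}
If $\nabla\Lambda(\theta)=y$, then $\theta$ maximises $\langle\cdot,y\rangle-\Lambda$, which vanishes at $0$. By \eqref{eq:laplace},
\begin{equation*}
0\ls\langle\theta,y\rangle-\Lambda(\theta)\ls\tfrac14\langle\theta,y'-q\rangle-\tfrac12h_{Q-q}(\theta)+n\log2\ls-\tfrac14h_{Q-q}(\theta)+n\log2.
\end{equation*}
Hence $\theta$ belongs to $\Theta:=3n(Q-q)^\circ$, the polar being taken in $F$. So $\nabla\Lambda(\Theta)$ contains a translate of $Q/4$, and by the Blaschke--Santal\'o inequality
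\begin{equation*}
4^{-l}|Q|\ls\int_\Theta\det\nabla^2\Lambda\ls\frac{(3n)^l\omega_l^2}{|Q|}\max_{\theta\in\Theta}\det\Cov(g_\theta).
\end{equation*}
Thus $\det\Cov(g_\theta)^{1/2}\gs(c\sqrt{l/n})^l|Q|$ for some $\theta$. Lemma \ref{lem:stein} and \eqref{eq:slicing} complete the proof.\qed

\section{Remarks and applications}\label{sec:remarks}

1. All our lower bounds come from one example. Let ${\cal S}_m$ be the set of real positive semidefinite matrices $A=(A_{ij})_{0\ls i,j\ls m}$ of trace one. It is a convex body in an affine space of dimension $n_m=m(m+3)/2$. Put $\Pi A=(A_{01},\ldots,A_{0m})$, and let $A'$ be the block $(A_{ij})_{1\ls i,j\ls m}$. We claim that
\begin{equation}\label{eq:example}
\Pi{\cal S}_m=\tfrac12B_2^m,\qquad\hbox{while}\qquad\Pi\bigl(\underline{{\cal S}_m}_{\,A}\bigr)\subseteq(A')^{1/2}B_2^m\quad\hbox{for every }A\in{\cal S}_m.
\end{equation}
For the first assertion, note that $|\Pi A|^2\ls A_{00}\,\tr A'\ls\frac14$, and that the matrices $\frac12(1,u)(1,u)^T$ with $|u|=1$ are mapped to $u/2$. For the second, suppose that $A\pm U\succeq0$, and let $a\perp e_0$ and $t>0$. Testing $A-U$ on $a+te_0$ and $A+U$ on $a-te_0$, and adding, gives
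\begin{equation*}
4t\langle Ua,e_0\rangle\ls2\langle Aa,a\rangle+2t^2A_{00}.
\end{equation*}
Optimising in $t$, we obtain $\langle a,\Pi U\rangle\ls\langle A'a,a\rangle^{1/2}$, as required.

Since $\tr A'\ls1$, the ellipsoid in \eqref{eq:example} has Gaussian width at most $1$ and volume at most $m^{-m/2}\omega_m$.

\medskip

2. \emph{Optimality of Theorem \ref{thm:main}.} Given $n\gs2$, let $m$ be the largest integer with $n_m\ls n$, so that $m\simeq\sqrt n$. Place ${\cal S}_m\times[-1,1]^{n-n_m}$ in $\R^n$ so that the first $m$ coordinates are given by $\Pi$, and multiply the other coordinates by a small $\varepsilon>0$.

The resulting body $K$ projects onto $\frac12B_2^m$. Hence $w(K)\gs c\sqrt m$ and $N(K,\frac14B_2^n)\gs2^m$. If $\varepsilon$ is small enough, \eqref{eq:example} gives $w(\underline K_z)\ls2$ for every $z$, which settles \eqref{eq:main-width}.

By Sudakov's inequality we also have $\log N(\underline K_z,tB_2^n)\ls C/t^2$. Suppose that $N(K,DtB_2^n)\ls N(\underline K_z,tB_2^n)^p$ for all $t$. Taking $t=1/(4D)$, we obtain $D\gs c\sqrt{m/p}\gs c'n^{1/4}/\sqrt p$.

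\medskip

3. \emph{Optimality of Theorem \ref{thm:proj}.} We may assume that $n\gs2l$. Let $r=\min\{l,\lfloor n/(2l)\rfloor\}$, and split $l$ into $\lceil l/r\rceil$ nearly equal parts $m_i$. Then $r/4\ls m_i\ls r$ and $\sum_in_{m_i}\ls2rl\ls n$.

Let $K\subset\R^n$ be the product of the bodies ${\cal S}_{m_i}$ and a cube, and choose coordinates in which the product of the maps $\Pi$ is the orthogonal projection onto a subspace $F\in G_{n,l}$. By \eqref{eq:example}, for every $z$,
\begin{equation*}
|\Proj_F(K)|\gs\prod_i\Bigl(\frac{\sqrt{m_i}}2\Bigr)^{m_i}|\Proj_F(\underline K_z)|\gs\Bigl(\frac{\sqrt r}4\Bigr)^l|\Proj_F(\underline K_z)|.
\end{equation*}

\medskip

4. The centre in Theorem \ref{thm:proj} has to depend on $F$. Let $K$ be a simplex and let $z\in K$ be arbitrary. The $l$ smallest barycentric coordinates of $z$ have average at most $1/(n+1)$. These coordinates map $z+\underline K_z$ into a box of volume at most $(2/(n+1))^l$, whereas they map $K$ onto a simplex of volume $1/l!$. For the corresponding subspace the ratio of volume radii is therefore at least $(n+1)/(2l)$.

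\subsection{Application to the Gaussian projection}

\noindent{\it Proof of Theorem \ref{thm:kappa}.} Let $f$ and $x_1,\ldots,x_m$ be as in \eqref{eq:def-kappa}. We abbreviate $f(G)$ to $f$, and we normalise so that $\E\|f\|_K^2=1$. Define $P:\R^n\to\R^m$ by $Py=(\langle x_i,y\rangle)_{i\ls m}$. Then
\begin{equation*}
\Bigl\|\sum_ig_ix_i\Bigr\|_K=h_{PK^\circ}(G),
\end{equation*}
and our task is to bound $w:=w(PK^\circ)$.

\smallskip

{\bf Step 1.} To each $y\in K^\circ$ we attach the function
\begin{equation*}
p_y:=1+\|f\|_K-\langle f,y\rangle.
\end{equation*}
Since $-K\subseteq sK$, where necessarily $s\gs1$, we have $1\ls p_y\ls1+(1+s)\|f\|_K$. Thus $(\E p_y^2)^{1/2}\ls3s$. Since $f$ has mean zero, $\E p_y\ls2$.

Let $\varphi:\R^m\to\R$ be $1$-Lipschitz, let $\xi=\varphi(G)-\E\varphi(G)$, and let $a=2\sqrt{\log(3s)}$. Gaussian concentration gives $\E(\xi-a)_+^2\ls2e^{-a^2/2}$. By the Cauchy--Schwarz inequality,
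\begin{equation}\label{eq:level-one}
\E[p_y\xi]\ls2a+3s\sqrt2\,e^{-a^2/4}\ls h:=6\sqrt{\log(3s)}.
\end{equation}
We have $P(y-y')=\E[(p_{y'}-p_y)G]$ for $y,y'\in K^\circ$. Applying \eqref{eq:level-one} to linear functions, we conclude that $\diam(PK^\circ)\ls2h$.

\smallskip

{\bf Step 2.} Apply Proposition \ref{prop:key} to the body $K^\circ$, the map $P$ and $d=2h$. We obtain $z\in{\rm int}(K^\circ)$ and an even log-concave probability measure $\nu$ on $L:=\underline{(K^\circ)}_z$. By \eqref{eq:key} and \eqref{eq:conc}, its covariance $\Sigma$ satisfies
\begin{equation}\label{eq:sigma}
\tr(P\Sigma P^T)\gs\frac{w^2}{40n}\qquad\hbox{and}\qquad P\Sigma P^T\preceq\frac1\beta\,{\rm Id},\qquad\hbox{where }\beta=\frac n{2h^2}.
\end{equation}
Consider the linear map $Y=\sqrt\beta\,\Sigma P^T:\R^m\to\R^n$, and let $\varphi(x)=\|Yx\|_L$.

The second inequality in \eqref{eq:sigma} says that $\sqrt\beta\,P\Sigma^{1/2}$ is a contraction, so $YY^T\preceq\Sigma$. For $u\in L^\circ$ this gives
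\begin{equation*}
|Y^Tu|^2\ls\int\langle x,u\rangle^2d\nu\ls1,
\end{equation*}
so $\varphi$ is $1$-Lipschitz. Also, by Jensen's inequality and \eqref{eq:BK},
\begin{equation*}
\E\varphi(G)\ls\E\|\Sigma^{1/2}G'\|_L\ls C\sqrt{\log(2n)}\int\|x\|_L\,d\nu\ls C\sqrt{\log(2n)}.
\end{equation*}

\smallskip

{\bf Step 3.} If $y\in L$, then $z+y\in K^\circ$, so $p_z-\langle f,y\rangle=p_{z+y}\gs0$. By homogeneity, $\langle f,y\rangle\ls p_z\|y\|_L$ for all $y\in\R^n$. Together with \eqref{eq:level-one} this yields
\begin{equation*}
\sqrt\beta\,\tr(P\Sigma P^T)=\tr(PY)=\E\langle f,YG\rangle\ls\E[p_z\,\varphi(G)]\ls2C\sqrt{\log(2n)}+h.
\end{equation*}
Comparing with \eqref{eq:sigma}, we arrive at
\begin{equation*}
w^2\ls40\sqrt{2n}\;h\,\bigl(2C\sqrt{\log(2n)}+h\bigr)\ls C'\sqrt n\,\log(3ns).
\end{equation*}
Finally, $h_{PK^\circ}$ is $2h$-Lipschitz because $0\in PK^\circ$. Hence $\E h_{PK^\circ}(G)^2\ls w^2+4h^2$, and the upper bound is proved.

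\smallskip

{\bf Step 4.} For the lower bound take $K={\cal S}_m\times[-1,1]^{n-n_m}$, with $m\simeq\sqrt n$ as in Remark 2 above. We will use a function with values in the first factor, so it suffices to treat ${\cal S}_m-A$ for a positive definite $A\in{\cal S}_m$. The Minkowski functional of this body, on symmetric matrices of trace zero, is
\begin{equation*}
\|U\|=\inf\{t>0:tA+U\succeq0\}.
\end{equation*}
Let $u_0,\ldots,u_m$ be an orthonormal eigenbasis of $A$, with eigenvalues $a_0,\ldots,a_m$. Put $\Gamma=\sum_{i=1}^mg_iu_i$ and $v=u_0+\Gamma$, and define
\begin{equation*}
f(G)=A^{1/2}vv^TA^{1/2}-\langle Av,v\rangle A.
\end{equation*}
This matrix has trace zero, and it has mean zero because $\E vv^T={\rm Id}$. Moreover
\begin{equation*}
\|f(G)\|\ls\langle Av,v\rangle=a_0+\sum_{i=1}^ma_ig_i^2,
\end{equation*}
so $\E\|f(G)\|^2\ls3$. The part of $f$ which is linear in $G$ is
\begin{equation*}
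\sum_ig_ix_i=A^{1/2}\bigl(u_0\Gamma^T+\Gamma u_0^T\bigr)A^{1/2}.
\end{equation*}
The matrix in brackets has least eigenvalue $-|G|$, so $\|\sum_ig_ix_i\|=|G|$. Therefore $\kappa({\cal S}_m-A)\gs\sqrt{m/3}\gs cn^{1/4}$.\qed

\medskip

Theorem \ref{thm:kappa} holds equally for the Rademacher projection. Given a mean-zero function on $\{-1,1\}^m$, compose it with the signs of the $g_i$ and apply Jensen's inequality in the variables $|g_i|$. This bounds the Rademacher constant by $\frac\pi2\kappa(K)$. The example in Step 4 works unchanged with random signs in place of the $g_i$.

\end{document}
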